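\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rema}[theorem]{Remark}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ov}{\overline}
\newcommand{\hh}{\widehat{h}}
\newcommand{\zabs}{\zeta_{\mathrm{abs}}}
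\newcommand{\zess}{\zeta_{\mathrm{ess}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fil}{Fil}

\title[A Kronecker theorem for vector bundles]{Heights of nef divisors and a Kronecker theorem for vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the theory of Néron and Tate, a numerically trivial line bundle on a projective variety over a number field has height bounded below only if it is torsion. We prove the analogous result in arbitrary rank. If $E$ is a vector bundle with numerically trivial determinant on a smooth projective variety, then the height of $\cO_E(1)$ is bounded below if and only if $E$ is unipotent on a finite étale cover. We deduce this from a general theorem: a nef line bundle that is not numerically trivial, has no Lelong numbers, and has semi-ample reduction at one prime has essential minimum $-\infty$. As applications, we determine all vector bundles on curves whose height is bounded below, and we show that the height of Mumford's strictly nef divisor is unbounded below on every non-empty Zariski open set.
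\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Semi-ample line bundles are nef, and the classical counterexamples to the converse come from flat bundles. The simplest is a non-torsion line bundle of degree zero on a curve. A subtler one is due to Mumford. Let $E$ be a vector bundle on a curve given by a representation of the fundamental group with dense image in $\mathrm{SU}(2)$. Then $\cO_E(1)$ has positive degree on every curve of the ruled surface $\bP(E)$, although none of its positive multiples has a section. Chern classes cannot tell such a bundle from the trivial one.

Heights provide a finer test. Let $\ov D$ be an adelic line bundle on a projective variety $X$ over a number field $K$. Its absolute and essential minima are
\[\zabs(\ov D)=\inf_{x\in X(\ov K)}\hh_{\ov D}(x),\qquad \zess(\ov D)=\sup_{U}\inf_{x\in U(\ov K)}\hh_{\ov D}(x),\]
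where $U$ runs over the non-empty open subsets of $X$. Whether they equal $-\infty$ depends only on $D$, and
\[D\text{ semi-ample}\ \Longrightarrow\ \zabs(\ov D)>-\infty\ \Longrightarrow\ D\text{ nef}.\]
When $D$ is big and $\ov D$ is semi-positive, Ballaÿ \cite{Ba21,Ba22} identified the two minima with the infimum and the maximum of the Boucksom--Chen concave transform. In \cite{Ba22} he also obtained a formula for $\zabs(\ov D)$ without the bigness assumption. This leaves a basic question: on the boundary of the nef cone, when are these minima finite? For numerically trivial $D$ the answer is Kronecker's theorem for the Néron--Tate height: $D$ must be torsion. The goal of this paper is to answer the question for the line bundles arising from flat bundles of arbitrary rank.

\subsection{Main results}
Let $X$ be a smooth projective geometrically connected variety over $K$, and let $E$ be a vector bundle on $X$. We write $\bP(E)$ for the bundle of rank one quotients of $E$, and $h_E$ for a Weil height attached to $\cO_E(1)$. The choice of a Hermitian model of $E$ makes each fiber into a Hermitian vector bundle $\ov E_x$ over a ring of integers. We say that $E$ is \emph{virtually unipotent} if its pullback to some finite étale cover of $X_{\ov K}$ is a successive extension of trivial line bundles.

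\begin{theorem}[§\,\ref{secKron}]\label{thmA}
Assume that $\det E$ is numerically trivial. The following conditions are equivalent:
\begin{enumerate}
\item $h_E$ is bounded below on $\bP(E)(\ov K)$;
\item the normalized slopes of $\ov E_x$ are bounded as $x$ runs over $X(\ov K)$;
\item $E$ is virtually unipotent.
\end{enumerate}
\end{theorem}

A stable bundle of degree zero on a curve comes from a unitary representation \cite{NS}, which is a transcendental object. Theorem \ref{thmA} says that heights of algebraic points detect whether this representation has finite image. No assumption is made on the metrics or on the reductions of $E$. The statement is false over $\bC(t)$, as constant bundles show.

Theorem \ref{thmA} rests on a result about arbitrary nef line bundles.

\begin{defi}\label{defdiffuse}
Let $D$ be a nef line bundle on $X$, and let $A$ be an ample one.
\begin{enumerate}
\item We say that $D$ is \emph{diffuse} if for every $x\in X(\ov K)$ and every $\sigma>0$ there is $\tau>0$ such that $\ord_xs\le\sigma n$ for all non-zero $s\in H^0(X_{\ov K},nD+mA)$ with $0\le m\le\tau n$.
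\item We say that $D$ has \emph{semi-ample reduction} at a finite place $v$ if a positive multiple of $D$ extends to a line bundle on a model of $X$ at $v$ that is semi-ample on the special fiber.
\end{enumerate}
\end{defi}

The first condition does not depend on $A$. It holds when no closed positive current in $c_1(D)$ has a positive Lelong number.

\begin{theorem}[§\,\ref{secdiffuse}]\label{thmB}
Let $D$ be a diffuse line bundle on $X$ that is not numerically trivial. If $D$ has semi-ample reduction at one finite place, then $\zess(\ov D)=-\infty$ for every adelic metric on $D$.
\end{theorem}

To our knowledge, the problem settled by Theorem \ref{thmA} was open already for stable bundles of rank two on a curve. The closest earlier results are of a different kind. The arithmetic Bogomolov inequality (see \cite{Mo94}, and \cite{Zh26} for recent extensions) gives the sign of the arithmetic discriminant of a Hermitian model of $E$. Gasbarri \cite{Ga} constructed a height on moduli spaces of semistable bundles, and bounded it on bundles coming from the fundamental group scheme. Over $\ov\bF_p$, Moriwaki \cite{Mo15} showed that pseudo-effective divisors on projective bundles over curves are $\bQ$-effective, so that Mumford's example has no counterpart there.

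\subsection{Application to vector bundles on curves}
On a curve, the assumption on the determinant can be removed.

\begin{coro}[§\,\ref{seccurves}]\label{corcurves}
Let $E$ be a vector bundle on a smooth projective curve over $K$. Then $h_E$ is bounded below if and only if $E$ has an ample subbundle, possibly zero, with virtually unipotent quotient.
\end{coro}

\begin{coro}[§\,\ref{seccurves}]\label{corMumford}
Let $E$ be a stable bundle of rank two and degree zero on a smooth projective curve over $K$. If the closure of its unitary monodromy contains $\mathrm{SU}(2)$, then $h_E$ is unbounded below on every non-empty open subset of $\bP(E)$.
\end{coro}

Brenner's bundles on Fermat curves \cite{Br} give examples over $\bQ$; see \cite{La26}.

\subsection{Ideas of proof}
We compare a rigidity property at an Archimedean place with a flexibility property at a finite place.

The link between them is a global form of Ballaÿ's adelic Cauchy inequality \cite[Proposition 3.1]{Ba22}. He differentiates a small section at a point in order to bound the height of that point. We keep the derivative as a global section, in the spirit of \cite{EKL}, and control its height. For diffuse $D$ this produces small sections without base points. It also shows that $\zabs(\ov D)=\zess(\ov D)$ for \emph{every} adelic metric.

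Suppose now that $D$ is globally generated modulo a prime, and let $x$ be a point of nearly minimal height. We modify the metric along the fiber through $x$ of the morphism defined by $D$ modulo that prime. This lowers the height of $x$ by a fixed amount. A variational estimate in the style of \cite{SUZ} shows that it lowers the essential minimum by at most about half as much. This contradiction proves Theorem \ref{thmB}.

For Theorem \ref{thmA}, we apply this to a flag bundle inside $\bP(E)$, where $\cO_E(1)$ is diffuse by the maximum principle. The reductions of a semistable bundle need not be strongly semistable \cite{Br}, so $\cO_E(1)$ may fail to be nef modulo $p$. We construct a better model on a ramified cover, using the Higgs--de Rham flow of Lan, Sheng and Zuo \cite{LSZ19} and a method of Faltings \cite{Fa}.

\subsection{Organization of the paper}
Section \ref{secadelic} recalls known results on adelic line bundles. Section \ref{secdiff} treats the differentiation of small sections, and section \ref{secred} constructs the models at a finite place. Theorem \ref{thmB} is proved in section \ref{secdiffuse}, and the results on vector bundles in section \ref{secappl}.

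\subsection{Conventions and terminology}
We fix $\ov K\subset\bC$. For a place $v$ of $K$ we put $n_v=[K_v:\bQ_v]/[K:\bQ]$, and $|\cdot|_v$ extends the usual absolute value of $\bQ_v$ to $\bC_v$. A \emph{model at $v$} is a flat projective model over the local ring of $\cO_K$ at $v$. An \emph{adelic constant} is a family of real numbers $C_v\ge1$, almost all equal to $1$. Line bundles are written additively. Throughout, $X$ is smooth, projective and geometrically connected, of dimension $d\geq1$.

\section{Adelic line bundles}\label{secadelic}

We use adelic $\bQ$-line bundles with continuous metrics, as in \cite{Zh95b} and \cite[§\,2]{Ba22}. The height of a non-zero section $s$ of $nL$ is
\[h(s)=\sum_vn_v\ln\|s\|_{v,\sup}.\]
Like all heights below, it is invariant under finite extensions of $K$. We have $h(ss')\le h(s)+h(s')$, and
\begin{equation}\label{eqLiouville}
n\,\hh_{\ov L}(x)\ge-h(s)\quad\text{if }s(x)\ne0.
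\end{equation}
By rescaling the Archimedean metrics, we can add any constant to $\hh_{\ov L}$.

\begin{theorem}[Ballaÿ, Qu--Yin]\label{thmess}
If $L$ is ample and $t<\zess(\ov L)$, then some positive multiple $nL$ has a non-zero section $s$ with $h(s)\le-nt$.
\end{theorem}

\begin{proof}
Let $\ov L(c)$ be the rescaling of $\ov L$ with height function $\hh_{\ov L}-c$. An adelic line bundle with non-negative essential minimum is pseudo-effective, by \cite[Theorem 1.7]{QY}; the semi-positive case is in \cite{Ba21}. So $\ov L(t')$ is pseudo-effective for some $t'>t$. Moreover $\ov L(c)$ is big for $c\ll0$. Taking a convex combination, we find that $\ov L(t'')$ is big for some $t''>t$, and a multiple of it has a small section.
\end{proof}

If $L$ is ample and $\ov L$ is semi-positive, we put $\hh_{\ov L}(X)=h_{\ov L}(X)/((d+1)L^d)$. Zhang's inequalities (\cite[Theorem 5.2]{Zh95a}, see \cite[Theorem 6.5]{Ba22}) give
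\begin{equation}\label{eqZhang}
\zess(\ov L)\ge\hh_{\ov L}(X)\ge\zabs(\ov L).
\end{equation}
Suppose that $\ov L'$ is obtained by multiplying the norms of $\ov L$ by functions $e^{u_v}$, and that it is also semi-positive. Multilinearity of heights gives
\begin{equation}\label{eqvar}
h_{\ov L'}(X)=h_{\ov L}(X)-\sum_vn_v\sum_{i=0}^d\int_{X_v^{\mathrm{an}}}u_v\;c_1(\ov L)^{d-i}c_1(\ov L')^i.
\end{equation}
The measures here are positive, of mass $L^d$. For a metric given by a line bundle $\mathcal L$ on a normal model, $c_1(\ov L)^d$ is supported on the points attached to the components $Z$ of the special fiber. The mass of such a point is $\mathcal L^d\cdot Z$ times the multiplicity of $Z$ \cite{CL}.

\section{Differentiation of small sections}\label{secdiff}

\subsection{Uniform charts}
Let $\ov D$ and $\ov A$ be adelic line bundles on $X$. We fix $x\in X(K)$ and $\varepsilon>0$.

\begin{lemma}\label{lemcharts}
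There exist
\begin{itemize}
\item an affine neighbourhood $U$ of $x$, an étale map $z\colon U\to\mathbb A^d_K$, and generators $e_D,e_A$ of $D,A$ on $U$,
\item an adelic line bundle $\ov M$ on $X$ with a global section $b$ such that $b(x)\ne0$,
\item real numbers $\varepsilon_v\ge0$, almost all zero, with $\sum n_v\varepsilon_v\le\varepsilon/2$,
\end{itemize}
with the following property. For every $v$ and every $u\in U(\bC_v)$, the map $z$ has an analytic section through $u$ on an open polydisc centered at $z(u)$ of radius at least $\|b(u)\|_v$. On the image of this section, $\ln\|e_D\|_v$ and $\ln\|e_A\|_v$ differ from their values at $u$ by at most $\varepsilon_v$.
\end{lemma}

\begin{proof}
Write $D=L_1-L_2$ and $A=L_3-L_4$ with each $L_i$ very ample. Choose a basis $(t_{il})_l$ of $H^0(X,L_i)$ with $t_{i0}(x)\ne0$, and put $e_D=t_{10}/t_{20}$ and $e_A=t_{30}/t_{40}$. Then
\begin{equation}\label{eqmetric}
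\ln\|e_D\|_v=\ln\max_l|t_{2l}/t_{20}|_v-\ln\max_l|t_{1l}/t_{10}|_v+\varphi_v,
\end{equation}
where $\varphi_v$ is continuous on $X_v^{\mathrm{an}}$ and vanishes for almost all $v$. A similar formula holds for $e_A$. The function $\varphi_v$ is uniformly continuous on $X(\bC_v)$ for the projective distance defined by $L_1$. At an Archimedean place this follows from compactness. At a finite place it holds for model functions, and these are uniformly dense.

Choose a neighbourhood of $x$ on which no $t_{i0}$ vanishes, of the form
\[U=\Spec K[z_1,\dots,z_d,y_1,\dots,y_N]/(P_1,\dots,P_N),\]
with $(\partial P_i/\partial y_j)$ invertible on $U$. After adding variables and equations, we may assume that the functions $t_{il}/t_{i0}$ are among the $y_j$. Let $|u|_v$ be the maximum of $1$ and the absolute values of the coordinates of $u$.

The Taylor coefficients of the $P_i$ at $u$, and the entries of the inverse Jacobian matrix, are finitely many regular functions of $u$. They are therefore bounded by an adelic constant times a power of $|u|_v$. The contraction argument of the implicit function theorem then gives an adelic constant $(C_v)$ and an integer $c\geq1$ such that the following holds. For $0<\eta\le1$, the map $z$ has a section through $u$ on the open polydisc of radius $\eta/(C_v|u|_v^c)$, along which each coordinate moves by less than $\eta$.

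Along this section, the first two terms of \eqref{eqmetric} are constant if $v$ is finite, and each varies by at most $\ln(1+\eta)$ otherwise. The projective distance to $u$ is $O(\eta)$, uniformly in $u$. So we can choose $\eta=\eta_v$, equal to $1$ for almost all $v$, such that the variations are bounded by suitable $\varepsilon_v$.

Finally, take a section $b_0$ of an ample line bundle that vanishes on $X\setminus U$ but not at $x$. After replacing it by a power, all the $b_0z_i$ and $b_0y_j$ extend to $X$. For any adelic metric, $\|b_0(u)\|_v|u|_v$ is then bounded by an adelic constant. We put $b=b_0^c$ and rescale the metric at finitely many places, so that $\|b(u)\|_v\le\eta_v/(C_v|u|_v^c)$.
\end{proof}

\begin{prop}\label{propdiff}
Let $\ov M$ be as in Lemma \ref{lemcharts}. Let $0\le m\le n$ be integers, let $s\in H^0(X,nD+mA)$ be non-zero, and put $j=\ord_xs$. There is a section $s'\in H^0(X,nD+mA+jM)$ with
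\[s'(x)\ne0\quad\text{and}\quad h(s')\le h(s)+\varepsilon n.\]
\end{prop}

\begin{proof}
Write $s=g\,e_D^ne_A^m$ on $U$. There is a multi-index $\alpha$ with $|\alpha|=j$ such that $g_\alpha=\frac1{\alpha!}\partial_z^\alpha g\in\cO(U)$ does not vanish at $x$. Put $s'=g_\alpha e_D^ne_A^mb^j$. For $u\in U(\bC_v)$, the number $g_\alpha(u)$ is a Taylor coefficient of $g$ on the polydisc of Lemma \ref{lemcharts}. Cauchy's inequality gives
\[\|s'(u)\|_v\le e^{(n+m)\varepsilon_v}\|s\|_{v,\sup}.\]
At an Archimedean place this shows that $s'$ has no poles on $X$. Since $U(\bC_v)$ is dense in $X_v^{\mathrm{an}}$, the same bound holds for $\|s'\|_{v,\sup}$. It remains to sum over $v$.
\end{proof}

\subsection{Small sections of diffuse line bundles}
We say that $\ov A$ is \emph{normalized} if $A$ is ample and some positive multiple of $A$ is generated by sections of negative height. For $A$ ample this can be achieved by rescaling the Archimedean metrics. It implies $\hh_{\ov A}\ge0$. For such an $\ov A$ we put
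\[\zeta^+(\ov D)=\inf_{\tau\in\bQ_{>0}}\zess(\ov D+\tau\ov A),\]
so that $\zeta^+(\ov D)\ge\zess(\ov D)\ge\zabs(\ov D)$.

\begin{prop}\label{propgen}
Let $\ov D$ be any adelic line bundle with $D$ diffuse.
\begin{enumerate}
\item If $\zeta^+(\ov D)>0$, then for every rational $\tau>0$, some positive multiple of $D+\tau A$ is generated over $\ov K$ by sections of negative height.
\item We have $\zabs(\ov D)=\zess(\ov D)=\zeta^+(\ov D)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $x\in X(\ov K)$. We enlarge $K$ so that $x$ is rational. Choose $\varepsilon$ with $0<2\varepsilon<\zeta^+(\ov D)$, and let $\ov M$ be given by Lemma \ref{lemcharts}. For some $k\geq1$ there is a section $a$ of $kA-M$ with $a(x)\ne0$. Since $\ov A$ is normalized, we may increase $k$ and assume that $h(a)\le0$.

Choose a rational $\tau'\le\min(1,\tau/2)$ as in Definition \ref{defdiffuse}, for $\sigma=\tau/2k$. Theorem \ref{thmess}, applied to $\ov D+\tau'\ov A$, gives a non-zero section $s$ of $nD+mA$ with $m=\tau'n$ and $h(s)\le-2\varepsilon n$. Its order $j$ at $x$ is at most $\tau n/2k$.

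Let $s'$ be given by Proposition \ref{propdiff}. Then $s'a^j$ is a section of $nD+(m+jk)A$ of negative height that does not vanish at $x$, and $m+jk\le\tau n$. We multiply a power of it by a section of a multiple of $A$ that has non-positive height and does not vanish at $x$. This gives a section of a multiple of $D+\tau A$, of negative height and non-zero at $x$.

By quasi-compactness, finitely many of these sections have no common zero. Suitable powers of them lie in the same multiple of $D+\tau A$.

(2) If $\zeta^+(\ov D)>0$, then (1) and \eqref{eqLiouville} give $\hh_{\ov D}+\tau\hh_{\ov A}\ge0$ for all $\tau>0$. Hence $\zabs(\ov D)\ge0$. Applying this to the rescalings of $\ov D$, we get $\zabs(\ov D)\ge\zeta^+(\ov D)$.
\end{proof}

\section{Reduction of semistable bundles}\label{secred}

In this section $C$ is a smooth projective geometrically connected curve over $K$, and $E$ is a semistable bundle on $C$ of rank $r$ and degree zero.

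\begin{theorem}\label{thmred}
For all but finitely many finite places $v$ of $K$, there exist a finite extension $K'/K$, a place $v'$ above $v$, a finite cover $C'\to C_{K'}$ by a smooth geometrically connected curve, and a model $\cC'$ of $C'$ at $v'$, with the following property. The pullback of $E$ extends to a vector bundle $\cW$ on $\cC'$ whose restriction to the special fiber becomes trivial on a finite étale cover.
\end{theorem}

\begin{rema}
In the language of Deninger and Werner \cite{DW}, $E$ has potentially strongly semistable reduction at $v$. A representation modulo $p$ is attached to the reduction of $E$ in \cite[Corollary 1.6]{LSZ19}, using \cite[Chapter II]{Fa}. Our proof follows that construction and keeps track of lattices in $E$. A 2024 preprint of Andreatta, which we quote from memory, announced a criterion that would conflict with Theorem \ref{thmred} for Brenner's bundles. We therefore give the proof in full.
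\end{rema}

We assume that $v$ is unramified over a prime $p>4r^2$, that $C$ has good reduction at $v$, and that $E$ extends to a vector bundle $\mathcal E$ with semistable reduction. By openness of semistability, this excludes finitely many places.

Let $V$ be a valuation ring of $\ov K$ above $v$, and let $O\subset V$ be the strict henselization of the local ring at $v$. Then $O/p^2=W_2(k)$ with $k=\ov\bF_p$. We write $\cC$ for the smooth model over $O$, and $E_0$ for the restriction of $\mathcal E$ to $\cC_k$. Local formulas refer to an affine open set $\Spec R\subset\cC$ with an étale coordinate $x$.

\subsection{The Higgs--de Rham flow}
Let $(G,\theta)$ be a nilpotent Higgs bundle of rank $r$ on $\cC_k$, and write $\theta=\theta_x\,dx$. Let $F$ be the absolute Frobenius. We use the description in \cite{LSZ15} of the inverse Cartier transform $C^{-1}(G,\theta)$ of Ogus and Vologodsky \cite{OV}. For each lift of Frobenius $\Phi(g)=g^p+p\delta_\Phi(g)$ to $R/p^2$, it is identified with $F^*G$, with the connection
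\[\nabla=\nabla_{\mathrm{can}}+F^*\theta_x\,\frac{d\Phi(x)}p.\]
The passage from $\Phi$ to $\Phi'$ is given by $\exp\big((\delta_\Phi(x)-\delta_{\Phi'}(x))F^*\theta_x\big)$.

\begin{theorem}[{\cite[Theorem 1.5]{LSZ19}, see also \cite{La14}}]\label{thmflow}
There are nilpotent Higgs bundles $(E_m,\theta_m)$ for $m\ge0$, with $\theta_0=0$, and Griffiths transverse filtrations by subbundles on $H_m=C^{-1}(E_m,\theta_m)$, such that $(E_{m+1},\theta_{m+1})$ is the graded Higgs bundle of $H_m$. Moreover, $(E_{n+f},\theta_{n+f})\simeq(E_n,\theta_n)$ for some $n\ge0$ and $f\ge1$.
\end{theorem}

Deleting the indices with zero graded piece preserves transversality and the underlying Higgs bundle. So we may assume that $\Fil^0=H_m$ and $\Fil^{\ell+1}=0$, where $\ell=r-1$.

\subsection{Lattices on the absolute integral closure}
Let $\cC^+$ be the normalization of $\cC_V$ in an algebraic closure of its function field. We denote its structure sheaf by $\cO^+$, and the preimage of $\Spec R$ by $\Spec R^+$. Fix compatible elements $p^a\in\ov K$ for $a\in\bQ$. Put $\pi=-p^{1/p}$, so that $\pi^p=-p$.

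The ring $R^+$ is normal and contains $p$-th roots of all its elements. Hence the $p$-th power map is an isomorphism
\[\phi\colon\cO^+/p^{a/p}\longrightarrow\cO^+/p^a\qquad(0<a\le1).\]

By a \emph{root} we mean a ring homomorphism $\lambda\colon R/p\to R^+/p$ with $\lambda(g)^p=g$ for all $g$. Equivalently, $\lambda$ lifts $\phi^{-1}\colon R/p\to R^+/\pi$. Roots exist by smoothness. Any two of them agree on $k$, and agree modulo the ideal $(\pi)$, whose $p$-th power is zero.

For a bundle with connection $H$ on $\cC_k$, the Taylor formula therefore gives isomorphisms
\begin{equation}\label{eqTaylor}
\lambda^*H\to\lambda'^*H,\qquad\lambda^*s\mapsto\sum_{j<p}\frac{(\lambda(x)-\lambda'(x))^j}{j!}\,\lambda'^*(\nabla_{\partial_x}^js).
\end{equation}
They are independent of $x$ and satisfy the cocycle condition. So the $\lambda^*H$ glue to a locally free $\cO^+/p$-module $\bM(H)$. For example, $\bM(H_0)=\mathcal E\otimes\cO^+/p$.

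\begin{lemma}\label{lemcartier}
Let $H=\Fil^0\supset\dots\supset\Fil^{\ell+1}=0$ be a Griffiths transverse filtration by subbundles, with graded Higgs bundle $(G,\theta)$. The submodules $\sum_{i=0}^\ell\pi^{\ell-i}\lambda^*\Fil^i$ glue to a submodule $\cN\subset\bM(H)$, and
\[\phi^*(\cN/\pi\cN)\simeq\bM(C^{-1}(G,\theta)).\]
\end{lemma}

\begin{proof}
Let $\lambda,\lambda'$ be roots. Choose lifts $u,u'\in R^+$ of $\lambda(x),\lambda'(x)$, and write $u-u'=\pi y$. If $s$ is a section of $\Fil^i$, then \eqref{eqTaylor} sends $\pi^{\ell-i}\lambda^*s$ to
\[\sum_{j<p}\pi^{\ell-i+j}\,\frac{y^j}{j!}\,\lambda'^*(\nabla^j_{\partial_x}s).\]
By transversality, $\cN$ is well defined. Since $\ell<p$, the quotient $\cN/\pi\cN$ is locally $\lambda^*G/\pi$, and the formula shows that the transition maps are $\exp(y\,\lambda^*\theta_x)$. Thus $\phi^*(\cN/\pi\cN)$ is glued from copies of $G\otimes R^+/p$ by the maps $\exp(y^p\theta_x)$.

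We show that $\bM(C^{-1}(G,\theta))$ has the same description. Given $\lambda$ and $\Phi$, define
\[\iota\colon R/p^2\to R^+/p^2,\qquad\iota(g)=\widetilde{\lambda(g)}{}^{\,p}+p\,\lambda(\delta_\Phi(g)),\]
where the tilde denotes any lift. This is a ring homomorphism, being the composite of
\[R/p^2\to W_2(R/p)\to W_2(R^+/p)\to R^+/p^2.\]
It agrees with the natural map modulo $p$, so $g\mapsto(\iota(g)-g)/p$ is a derivation. The lift $\Phi$ identifies $\lambda^*C^{-1}(G,\theta)$ with $\lambda^*F^*G=G\otimes R^+/p$. Composing this identification with $\exp\big(\frac{\iota(x)-x}p\,\theta_x\big)$, we get an isomorphism
\[\gamma_\lambda\colon\lambda^*C^{-1}(G,\theta)\to G\otimes R^+/p\]
that does not depend on $x$. It does not depend on $\Phi$ either. Indeed, the values of $(\iota(x)-x)/p$ for $\Phi$ and $\Phi'$ differ by $\lambda(\delta_\Phi(x)-\delta_{\Phi'}(x))$, which matches the passage from $\Phi$ to $\Phi'$.

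To compare $\gamma_\lambda$ and $\gamma_{\lambda'}$, take $\Phi(x)=x^p$. Then $\nabla_{\partial_x}=\partial_x+x^{p-1}\Theta$, where $\Theta=F^*\theta_x$ commutes with $\partial_x$. In $\mathbb Z_{(p)}[x,\Theta,\Delta]/(\Delta^p)$ we have
\[\sum_{j<p}\frac{\Delta^j}{j!}(\partial_x+x^{p-1}\Theta)^j(1)=\exp\Big(\frac{(x+\Delta)^p-x^p-\Delta^p}{p}\,\Theta\Big),\]
as one sees over $\bQ$ from Taylor's formula for $\exp(x^p\Theta/p)$. Hence, read through $\gamma_\lambda$ and $\gamma_{\lambda'}$, the map \eqref{eqTaylor} is $\exp(c\,\theta_x)$ with
\[c=\frac{u'^p-x}p+\frac{u^p-u'^p-(\pi y)^p}p-\frac{u^p-x}p=y^p.\qedhere\]
\end{proof}

A \emph{lattice} is a locally free $\cO^+$-submodule of $\mathcal E\otimes\cO^+[1/p]$ that spans it. We construct lattices $\cV_0\supset\cV_1\supset\cdots$ together with isomorphisms
\begin{equation}\label{eqVm}
(\phi^m)^*(\cV_m/p^{1/p^m})\simeq\bM(H_m).
\end{equation}
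Take $\cV_0=\mathcal E\otimes\cO^+$. Given $\cV_m$, let $\cV_{m+1}$ be the preimage of $\cN\subset\bM(H_m)$.

Near a point of the special fiber, a basis of $H_m$ adapted to the filtration lifts to a basis $(s_l)$ of $\cV_m$. Then $\cV_{m+1}$ has the basis $(p^{(\ell-i_l)/p^{m+1}}s_l)$, where $i_l$ is the filtration index of $s_l$. So it is a lattice. Since $\ell<p$, its quotient by $p^{1/p^{m+1}}$ corresponds under \eqref{eqVm} to $\cN/\pi\cN$. Lemma \ref{lemcartier} gives \eqref{eqVm} for $m+1$.

\subsection{Fixed points of Frobenius}

\begin{proof}[Proof of Theorem \ref{thmred}]
Take $n$ and $f$ as in Theorem \ref{thmflow}, and put
\[\cV=\cV_n,\qquad\cV'=\cV_{n+f},\qquad q=p^f,\qquad a=p^{-n},\qquad b=a/2.\]
The bases above show that $\det\cV'=p^e\det\cV$, with
\[0\le e\le\frac{r(r-1)}{p-1}\,a<\frac a4.\]
Since $H_{n+f}\simeq H_n$, the isomorphisms \eqref{eqVm} give $(\phi^f)^*(\cV'/p^{a/q})\simeq\cV/p^a$. In other words, there is an additive map $\Psi\colon\cV'\to\cV/p^a$ that satisfies $\Psi(gs)=g^q\Psi(s)$ and sends local bases to local bases.

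Let $\bL\subset\cV'/p^b$ be the image of the Zariski sheaf
\[\{s\in\cV'\mid\Psi(s)\equiv s\bmod p^a\cV\}.\]
It is a sheaf of $\bF_q$-vector spaces on the special fiber of $\cC^+$.

Let $S$ be the local ring of $\cC^+$ at a point of that fiber. It is a normal local domain with algebraically closed fraction field, so it is henselian. Choose a basis of $\cV'$, and a basis of $\cV$ lifting its image under $\Psi$. Let $B\in\mathrm M_r(S)$ be the matrix of the inclusion $\cV'\subset\cV$. Then $p^eB^{-1}$ has entries in $S$. The congruence defining $\bL$ reads $z^{(q)}\equiv Bz\bmod p^a$, where $z^{(q)}$ is obtained by raising the entries of $z$ to the power $q$.

\begin{claim}\label{claimHensel}
Every solution $z\in S^r$ of this congruence is congruent modulo $p^b$ to a unique solution of $z^{(q)}=Bz$. The latter equation has exactly $q^r$ solutions in the fraction field of $S$, and all of them lie in $S^r$.
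\end{claim}

\begin{proof}
We have $(z+p^bt)^{(q)}-Bz=p^aQ(t)$, where $Q$ is a vector of polynomials over $S$. So $z+p^bt$ is an exact solution if and only if $t=p^{a-b}B^{-1}Q(t)$. As $a-b>e$, the coefficients on the right lie in the maximal ideal. Hensel's lemma gives a unique solution $t\in S^r$.

The algebra $S[z]/(z^{(q)}-Bz)$ is free of rank $q^r$, so all solutions are integral. At each of them the Jacobian matrix is $-B\big(1-qB^{-1}\mathrm{diag}(z_i^{q-1})\big)$. Its determinant is non-zero because $e<1$. Hence the solutions are simple.
\end{proof}

The chosen bases and the $q^r$ exact solutions are defined on a neighbourhood of our point, and the claim applies at each point of the special fiber in that neighbourhood. So $\bL$ is locally constant of rank $r$. Let $Z\in\mathrm M_r(S)$ be a matrix whose columns are exact solutions forming a basis of $\bL$. Put $e'=e/(q-1)$, so that $e'<b$.

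\begin{claim}\label{claimdet}
The element $\delta=p^{-e'}\det Z$ is a unit of $S$.
\end{claim}

\begin{proof}
From $Z^{(q)}=BZ$ we get $(\det Z)^q\equiv\det B\det Z\bmod p$. Therefore
\[\delta^q-\upsilon\delta\in p^{1-qe'}S,\]
where $\upsilon=p^{-e}\det B$ is a unit and $qe'<1$. So $\delta$ is integral over $S$, and lies in $S$. If it is not a unit, then $\delta^{q-1}-\upsilon$ is a unit, and $\delta\in p^{1-qe'}S$.

To exclude this, localize $S$ at a minimal prime over $p$. We obtain a rank one valuation ring $S'$ with the same fraction field. Its valuation $\nu$ is normalized by $\nu(p)=1$. By tilting \cite[§\,3]{Sch}, $S'/p$ is a quotient of a valuation ring $S^\flat$ with algebraically closed fraction field of characteristic $p$, compatibly with the valuations.

Lift $B$ modulo $p$ to $B^\flat\in\mathrm M_r(S^\flat)$. Then $\det B^\flat$ has valuation $e$. By Lang's theorem there is an invertible matrix $Z^\flat$ over the fraction field with $(Z^\flat)^{(q)}=B^\flat Z^\flat$. Its entries are integral, and its determinant has valuation $e'$.

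The columns of $Z^\flat$ give solutions of our congruence over $S'$. Claim \ref{claimHensel} also holds over $S'$, with the same exact solutions. So these columns are, modulo $p^b$, linear combinations of the columns of $Z$. Since $e'<b$, this forces $\nu(\det Z)\le e'$. Thus $\nu(\delta)=0$, and $\delta\notin p^{1-qe'}S$.
\end{proof}

Let $\cW\subset\cV'$ be the preimage of the submodule of $\cV'/p^b$ generated by $\bL$. By Claim \ref{claimdet}, the span of the columns of $Z$ contains $p^{e'}\cV'$. So $\cW$ is a lattice with these columns as a local basis, and
\[\cW/p^{b-e'}\simeq\bL\otimes_{\bF_q}\cO^+/p^{b-e'}.\]
In particular, the restriction $\cW_0$ of $\cW$ to $\cC^+\otimes_Vk$ satisfies $(F^f)^*\cW_0\simeq\cW_0$.

The scheme $\cC^+$ is a filtered inverse limit, with affine transition maps, of normal models $\cC'$ as in the statement. Likewise $\cC^+\otimes_Vk$ is the limit of their special fibers. So $\cW$, its generic identification with $E$, and the last isomorphism all descend to one such model. A bundle isomorphic to one of its Frobenius pullbacks becomes trivial on a finite étale cover \cite[Satz 1.4]{LS}.
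\end{proof}

\section{Heights of diffuse line bundles}\label{secdiffuse}

\begin{proof}[Proof of Theorem \ref{thmB}]
After replacing $D$ by a multiple, we have a model $(\cX,\cD)$ of $(X,D)$ at $v$ such that $\cD$ is globally generated on $\cX/\varpi$, where $\varpi$ is a uniformizer at $v$. Let $\psi\colon\cX/\varpi\to\bP^N$ be the corresponding morphism. We put
\[\lambda=-\ln|\varpi|_v,\qquad\kappa=n_v\lambda.\]
The conclusion does not depend on the metric, so we assume that the metric of $\ov D$ at $v$ is given by $\cD$. We choose a normalized $\ov A$ whose metric at $v$ is given by a relatively ample line bundle $\mathcal A$ on $\cX$.

Suppose that $\zess(\ov D)>-\infty$. By Proposition \ref{propgen}\,(2), we can rescale the Archimedean metrics so that
\[0<\zabs(\ov D)=\zeta^+(\ov D)<\frac\kappa{2d}.\]
Choose a finite extension $K'/K$ and a point $x\in X(K')$ with $\hh_{\ov D}(x)<\kappa/2d$.

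\medskip
\textbf{Step 1.} We modify the metric near $x$. Let $w$ be a place of $K'$ above $v$, with local ring $O_w$. The image of $x$ under $\psi$ is a point of $\bP^N(O_w/\varpi)$. We choose coordinates $T_0,\dots,T_N$ over $O_w/\varpi$ in which this point is $(1:0:\dots:0)$.

Let $\mathcal I$ be the ideal, on $\cX_{O_w}$, of the fiber of $\psi$ over this point. Let $u_w=-\ln\max|g|_w$, where $g$ runs over local generators of $\mathcal I$. This is a model function. Since $\varpi\in\mathcal I$, we have
\[0\le u_w\le\lambda,\qquad u_w(x)=\lambda.\]

We claim that the metric $e^{u_w}\|\cdot\|_w$ on $D$ is semi-positive. It is the model metric of the line bundle generated by $\mathcal I\cD$ on the blow-up of $\mathcal I$. The sheaf
\[\mathcal F=\Big\{(s,g_1,\dots,g_N)\in\cD\oplus\cO^N\ \Big|\ s\equiv\sum_ig_i\,\psi^*T_i\bmod\varpi\Big\}\]
is an extension of $\cO^N$ by $\varpi\cD\simeq\cD$. So it is a vector bundle, nef on the special fiber. It maps onto $\mathcal I\cD$. Our line bundle is therefore a quotient of the pullback of $\mathcal F$, and is nef on the special fiber. This proves the claim.

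Let $\ov D'$ be obtained from $\ov D$ by multiplying the norm at each $w\mid v$ by $e^{u_w/d}$. Since $\sum_{w\mid v}n_w=n_v$, we have
\begin{equation}\label{eqdrop}
\hh_{\ov D'}(x)=\hh_{\ov D}(x)-\frac\kappa d<-\frac\kappa{2d}.
\end{equation}

\textbf{Step 2.} We construct a semi-positive metric on $H=D+\tau A$, for a rational $\tau>0$. By Proposition \ref{propgen}\,(1), there are finitely many sections $s_i$ of some $nH$, of negative height and without common zero. We work over a finite extension of $K'$ over which they are defined.

At the places above $v$ we keep the metric of $\ov D+\tau\ov A$, which is semi-positive. At every other place $w$ we multiply it by
\[\Big(\max_i\frac{\|s_i\|_w}{\|s_i\|_{w,\sup}}\Big)^{-1/n}\ge1.\]
The $n$-th power of the new metric is the pullback of a weighted maximum metric on a projective space, so it is semi-positive. Almost all the weights equal $1$. We obtain a semi-positive adelic $\bQ$-line bundle $\ov H$.

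The supremum norms of the $s_i$ are unchanged. By \eqref{eqLiouville},
\[0\le\hh_{\ov H}\le\hh_{\ov D+\tau\ov A}\quad\text{on }X(\ov K).\]
Hence $\hh_{\ov H}(X)\ge0$ by \eqref{eqZhang}.

\medskip
\textbf{Step 3.} Let $\ov H'$ be obtained from $\ov H$ by multiplying the norms above $v$ by $e^{u_w/d}$. We estimate its height.

We have $u_w=0$ at the point attached to a component of the special fiber, unless $\psi$ contracts this component to a point. On a contracted component $\cD$ is numerically trivial. So the contracted components have total mass at most $\tau^dA^d$ for $c_1(\ov H)^d$, and
\[\int u_w\,c_1(\ov H)^d\le\lambda\,\eta(\tau)H^d,\qquad\text{where }\eta(\tau)=\frac{\tau^dA^d}{(D+\tau A)^d}.\]
As $D$ is nef and not numerically trivial, $D\cdot A^{d-1}>0$. Therefore $\eta(\tau)\to0$ when $\tau\to0$.

By Step 1, above $v$ we can write $\ov H'=(1-\frac1d)\ov H+\frac1d\ov H''$ with $\ov H''$ semi-positive. So $\ov H'$ is semi-positive. Moreover, $c_1(\ov H)^{d-i}c_1(\ov H')^i$ is the sum of $(1-\frac1d)^ic_1(\ov H)^d$ and a positive measure of mass at most $\frac idH^d$. It follows that
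\[\int u_w\,c_1(\ov H)^{d-i}c_1(\ov H')^i\le\lambda\Big(\eta(\tau)+\frac id\Big)H^d.\]
The mean of $i/d$ over $0\le i\le d$ is $1/2$. By \eqref{eqZhang} and \eqref{eqvar},
\[\zess(\ov D'+\tau\ov A)\ge\zess(\ov H')\ge\hh_{\ov H'}(X)\ge-\frac\kappa d\Big(\eta(\tau)+\frac12\Big).\]

The left-hand side is non-decreasing in $\tau$, so letting $\tau$ tend to zero gives $\zeta^+(\ov D')\ge-\kappa/2d$. By Proposition \ref{propgen}\,(2), applied over $K'$, we get $\zabs(\ov D')\ge-\kappa/2d$. This contradicts \eqref{eqdrop}.
\end{proof}

\section{Applications}\label{secappl}

\subsection{Flag bundles}
Let $E$ be a stable bundle of degree zero and rank $r\ge2$ on a smooth projective curve $C$ over $\ov K$. By \cite{NS}, $E_\bC$ comes from an irreducible unitary representation $\rho$ of $\pi_1(C(\bC))$ on a vector space $W$. Assume that the closure $\Gamma$ of the image of $\rho$ is connected.

The complexification of $\Gamma$ is a connected reductive group acting irreducibly on $W$. It has a unique closed orbit $\Omega\subset\bP(W)$. This orbit has positive dimension, and $\Gamma$ acts transitively on it. Writing $\widetilde C$ for the universal cover of $C(\bC)$, we put
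\[Y=\widetilde C\times_\rho\Omega\subset\bP(E)(\bC).\]
It is a smooth connected projective variety.

The variety $Y$ is defined over $\ov K$. Indeed, $H^0(\Omega,\cO(n))$ is an irreducible quotient of $\mathrm{Sym}^nW$ of multiplicity one. So the equations of $Y$ of degree $n$ form a sum of isotypic components of $\mathrm{Sym}^nE_\bC$. These components are cut out by central idempotents of $\mathrm{End}(\mathrm{Sym}^nE)\otimes_{\ov K}\bC$, and such idempotents are defined over $\ov K$.

\begin{lemma}\label{lemdiffuse}
The restriction $D$ of $\cO_E(1)$ to $Y$ is diffuse and not numerically trivial.
\end{lemma}

\begin{proof}
The flat metric of $E$ induces a metric on $D$ with semi-positive curvature form $\omega$. So $D$ is nef. It is ample on the fibers $\Omega$, hence not numerically trivial.

The form $\omega$ vanishes on the leaves, that is, on the images of the sets $\widetilde C\times\{y\}$. Every leaf is dense in $Y$, because $\Gamma$ is transitive on $\Omega$. Let $\omega+dd^cu$ be a closed positive current in $c_1(D)$, with $u$ quasi-plurisubharmonic. The function $u$ is upper semi-continuous, so it attains its maximum. On the leaf through a maximum point it is subharmonic, hence constant. By density and upper semi-continuity, $u$ is constant on $Y$. Thus $\omega$ is the only closed positive current in $c_1(D)$.

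Suppose that $D$ is not diffuse. Then there are a point $x$, a number $\sigma>0$, and non-zero sections $s_i$ of $n_iD+m_iA$ with $m_i/n_i\to0$ and $\ord_xs_i>\sigma n_i$. The currents $[\mathrm{div}\,s_i]/n_i$ have bounded mass, so a subsequence converges to a closed positive current in $c_1(D)$. By semi-continuity, its Lelong number at $x$ is at least $\sigma$. This is impossible, since $\omega$ is smooth.
\end{proof}

\begin{theorem}\label{thmflag}
The height $h_E$ is unbounded below on every non-empty open subset of $Y$.
\end{theorem}

\begin{proof}
We enlarge $K$ so that all the data are defined over it, and apply Theorem \ref{thmred}. The image of $\pi_1(C'(\bC))$ in $\pi_1(C(\bC))$ has finite index. Since $\Gamma$ is connected, the pullback of $E$ to $C'$ has the same group $\Gamma$. Its flag bundle is $Y'=Y\times_CC'$, and it suffices to prove the theorem for $Y'$.

On the special fiber of $\bP(\cW)$, the line bundle $\cO_\cW(1)$ becomes globally generated on a finite étale cover. Taking norms of sections, we see that it is semi-ample. The closure of $Y'$ in $\bP(\cW)$ is therefore a model on which $\cO(1)$ has semi-ample reduction. We conclude by Lemma \ref{lemdiffuse} and Theorem \ref{thmB}.
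\end{proof}

\subsection{A Kronecker theorem for vector bundles}\label{secKron}
Let $E$ be a vector bundle on $X$. We extend it to a Hermitian vector bundle on a projective model of $X$ over $\cO_K$. For $x\in X(\ov K)$, let $m_E(x)$ be the infimum of the normalized degrees of the rank one quotients of $\ov E_x$ over $\ov K$.

Up to a bounded function, $m_E$ is independent of the choices and equals the infimum of $h_E$ on the fiber over $x$. We say that $E$ is \emph{bounded below} if $m_E$ is. This property is preserved by pullback, and it can be checked on a finite cover.

The absolute Siegel lemma \cite{RT,Zh95a} says that a Hermitian vector bundle of rank $r$ and normalized slope $\mu$ has a rank one quotient over $\ov K$ of degree at most $\mu+c(r)$, where $c(r)$ depends only on $r$. Hence
\begin{equation}\label{eqSiegel}
m_E(x)=\widehat\mu_{\min}(\ov E_x)+O(1).
\end{equation}

\begin{lemma}\label{lemext}
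Let $0\to E'\to E\to E''\to0$ be an exact sequence of vector bundles.
\begin{enumerate}
\item If $E'$ and $E''$ are bounded below, so is $E$.
\item If $E$ is bounded below, so is $E''$. If moreover $E''=\cO_X$, so is $E'$.
\end{enumerate}
\end{lemma}

\begin{proof}
After blowing up the model, we may give $E'$ and $E''$ the induced and quotient Hermitian structures. Then $m_{E''}\ge m_E$. A rank one quotient of $\ov E_x$ either factors through $\ov E''_x$, or has degree at least that of a rank one quotient of $\ov E'_x$. So $m_E\ge\min(m_{E'},m_{E''})$.

Suppose that $E''=\cO_X$. If $E'_x/N$ has rank one and degree $t$, then $E_x/N$ has rank two and degree $t+O(1)$. The absolute Siegel lemma gives $m_E(x)\le t/2+O(1)$. Hence $m_{E'}\ge2m_E+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If (3) holds, then $E$ and its dual are bounded below by Lemma \ref{lemext}\,(1). By \eqref{eqSiegel} this gives (2), and (2) implies (1).

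Assume (1). On a curve, a line bundle of negative degree has height unbounded below. So $\cO_E(1)$ is nef. As $\det E$ is numerically trivial, $E$ is numerically flat. It suffices to find a surjection from $E$ onto the trivial line bundle over a finite étale cover. Indeed, its kernel is then bounded below by Lemma \ref{lemext}\,(2), and (3) follows by induction on the rank.

Consider all the connected finite étale covers of $X_{\ov K}$, and on them all the non-zero quotient bundles of $E$ with numerically trivial determinant. Let $Q$ be one of minimal rank, and replace $X$ by the corresponding cover. Then $Q$ is numerically flat and bounded below.

By specialization, $Q_\bC$ has no non-zero quotient bundle of smaller rank with numerically trivial determinant, even on a finite étale cover. A numerically flat bundle on a complex projective manifold has a filtration by subbundles with unitary flat quotients \cite[Theorem 1.18]{DPS}. It follows that $Q_\bC$ comes from a unitary representation that stays irreducible on every connected finite étale cover. After passing to one more cover, the closure of its image is connected.

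Let $C\subset X_{\ov K}$ be a smooth complete intersection curve. By the Lefschetz theorem, $\pi_1(C(\bC))\to\pi_1(X(\bC))$ is surjective. So $Q|_C$ is stable of degree zero, with connected monodromy closure. Since it is bounded below, Theorem \ref{thmflag} shows that $Q$ has rank one.

The rest is classical. A positive multiple of $Q$ is the pullback of a class $\alpha\in\mathrm{Pic}^0(\mathrm{Alb}\,X)$, and its height is the Néron--Tate pairing $\langle\alpha,\mathrm{alb}(x)\rangle$ up to a bounded function. Every point of $\mathrm{Alb}\,X$ is a sum of a fixed number of points $\mathrm{alb}(x)$. So the homomorphism $\langle\alpha,\cdot\rangle$ is bounded below, and therefore zero. Hence $\alpha$ is torsion, and $Q$ becomes trivial on a finite étale cover.
\end{proof}

\subsection{Vector bundles on curves}\label{seccurves}

\begin{proof}[Proof of Corollary \ref{corcurves}]
Ample bundles are bounded below. So the condition is sufficient, by Theorem \ref{thmA} and Lemma \ref{lemext}\,(1).

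Conversely, suppose that $E$ is bounded below. Then it is nef, and its Harder--Narasimhan slopes are non-negative. Let $E'$ be the part of the Harder--Narasimhan filtration with positive slopes. It is ample by \cite[Theorem 2.4]{Ha}. The quotient $E/E'$ has degree zero and is bounded below, so it is virtually unipotent by Theorem \ref{thmA}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMumford}]
After passing to a finite étale cover, the closure of the monodromy is connected, and it still contains $\mathrm{SU}(2)$. Then $\Omega=\bP^1$ and $Y=\bP(E)$, so Theorem \ref{thmflag} applies.
\end{proof}

\end{document}
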